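\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem}
\usepackage[left=1.3in,right=1.3in,top=1.2in,bottom=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\R}{\mathbb R}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Sp}{\mathcal S}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\wto}{\rightharpoonup}

\begin{document}

\title[Uniform limits and the dominant energy condition]{On uniform limits of initial data sets and the dominant energy condition}
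\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we use twisted Dirac operators with local boundary conditions to characterize the dominant energy condition without differentiating the initial data. As an application, we prove in all dimensions that this condition is preserved when the metrics converge uniformly and the second fundamental forms converge weakly with bounded traces. This extends Gromov's $C^0$-closedness theorem for scalar curvature to the Einstein constraint equations. We also show that, in dimension at least three, the smooth initial data sets which are locally such limits of vacuum data are exactly those satisfying the dominant energy condition.
\end{abstract}
\maketitle

\section{Introduction}

Gromov proved that lower bounds on scalar curvature survive uniform limits of Riemannian metrics \cite{Gromov}. His proof compares small cubes with Euclidean ones, and is closely tied to his dihedral extremality and rigidity conjectures. Wang, Xie and Yu \cite{WXY} studied these conjectures through a boundary value problem for a twisted Dirac operator. The purpose of this paper is to apply that boundary value problem to a different question, namely the behavior of the dominant energy condition of general relativity under uniform limits.

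An initial data set on a manifold $M$ of dimension $n\geq 2$ is a pair $(g,k)$ of a Riemannian metric and a symmetric $2$-tensor. Both are assumed smooth throughout. Its energy and momentum densities are
\[
\mu=\tfrac12\big(\Sc(g)+(\tr k)^2-|k|^2\big),\qquad J=\dv k-d\tr k .
\]
The data are \emph{vacuum} if $\mu=0$ and $J=0$. They satisfy the \emph{dominant energy condition} if $\mu\geq|J|$. We use the following notion of convergence.

\begin{definition}\label{def:conv}
Initial data sets $(g_j,k_j)$ on $M$ converge \emph{$C^0$-weakly} to $(g,k)$ if
\begin{enumerate}[label=$(\arabic*)$]
\item $g_j\to g$ locally uniformly,
\item $k_j\wto k$ weakly in $L^1_{\rm loc}$, and
\item $\tr_{g_j}k_j$ is bounded in $L^p_{\rm loc}$ for some $p>n$.
\end{enumerate}
\end{definition}

For example, this holds if both $g_j$ and $k_j$ converge uniformly. Condition (3) is automatic for maximal data. No bound on the derivatives of $g_j$ is imposed.

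\begin{question}\label{q:closed}
Is the dominant energy condition preserved under $C^0$-weak limits?
\end{question}

\begin{question}\label{q:vacuum}
Which initial data sets are, locally, $C^0$-weak limits of vacuum initial data sets?
\end{question}

When $k_j=0$, Question \ref{q:closed} is answered by Gromov's theorem, of which Bamler gave a second proof by Ricci flow \cite{Bamler}. Two new difficulties appear in general. The momentum density contains the product of $k_j$ with the Christoffel symbols of $g_j$, which are uncontrolled. Also, the term $(\tr k_j)^2$ has the unfavorable sign under weak limits. Dihedral comparison theorems for initial data sets were proved by Tsang \cite{Tsang} and by B\"ar, Brendle, Chow and Hanke \cite{BBCH}. Their hypotheses involve the mean curvature of the faces, which is not stable under uniform perturbations of the metric.

Question \ref{q:vacuum} is the counterpart, for the constraint equations, of Burnett's problem on high frequency limits of vacuum spacetimes \cite{Burnett}. Burnett conjectured that these limits are described by massless Vlasov matter, which obeys the dominant energy condition. Green and Wald \cite{GW} derived the weak energy condition for the limit, assuming uniform bounds on the first derivatives of the metrics. Huneau and Luk \cite{HL} proved Burnett's conjecture in generalized wave coordinates, and Luk and Rodnianski \cite{LR} treated angularly regular metrics in a double null gauge. All these results assume bounds on derivatives of the metrics. To our knowledge, without such bounds Question \ref{q:closed} has been open even for uniformly convergent $k_j$.

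In this paper, we answer both questions. Our main theorem is the following.

\begin{theorem}\label{thm:closed}
Let $M$ be a manifold of dimension $n\geq2$ and $\Lambda$ a continuous function on $M$. Suppose that $(g_j,k_j)$ converges $C^0$-weakly to $(g,k)$, and that
\[
\mu(g_j,k_j)-|J(g_j,k_j)|_{g_j}\geq\Lambda\quad\text{for all }j.
\]
Then $\mu(g,k)-|J(g,k)|_g\geq\Lambda$. In particular, the dominant energy condition is closed under $C^0$-weak limits.
\end{theorem}

The argument is local, so $M$ need not be spin. The next theorem shows that limits of vacuum data obey no further local restriction.

\begin{theorem}\label{thm:vacuum}
Let $n\geq3$. An initial data set satisfies the dominant energy condition if and only if every point has a neighborhood on which it is a $C^0$-weak limit of vacuum initial data sets.
\end{theorem}

We shall derive Theorem \ref{thm:closed} from a criterion that plays the role of Gromov's cubes. Let $\|\cdot\|_1$ denote the trace norm of a linear map, that is, the sum of its singular values. Given a unit vector $v\in\R^n$, an $\R^n$-valued function $F$ and a vector field $G$, we set
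\begin{equation}\label{eq:W}
W=\dv G+|F|^2-|G|^2-(\tr k)\langle F,v\rangle-\big\|dF-k(G,\cdot)\otimes v\big\|_1 .
\end{equation}

\begin{definition}\label{def:barrier}
Let $U=\{|x|<\rho\}$ be a coordinate ball whose closure lies in the chart. A \emph{$\Lambda$-barrier} for $(g,k)$ on $U$ is a triple $(v,F,G)$ with the following properties, for some constants $c,C>0$.
\begin{enumerate}[label=$(\arabic*)$]
\item $F\colon U\to\R^n$ is smooth, $|F|\to\infty$ at $\partial U$, and $|dF|\leq C(1+|F|^2)$.
\item Near $\partial U$, the map $F/|F|$ extends smoothly up to $\partial U$, and it has degree one on $\partial U$.
\item $G$ is Lipschitz and compactly supported in $U$.
\item $W+\frac12\Lambda\geq c\,(1+|F|^2)$ almost everywhere on $U$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:criterion}
An initial data set satisfies $\mu-|J|\geq\Lambda$ if and only if it admits no $\Lambda$-barrier.
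\end{theorem}

If one regards the vector density $G\,dV_g$ as given, then \eqref{eq:W} contains no derivative of $g$ or $k$. Thus Theorem \ref{thm:criterion} suggests a definition of the dominant energy condition for continuous metrics.

Let us outline the proof. We take from \cite{WXY} (see also Lott \cite{Lott}) the twisted spinor bundle, the local boundary condition determined by a unit vector field, and the use of an index computation together with a Bochner formula. An observation in \cite[Section 6.1]{WXY} is that this vector field need not be the normal field of any comparison space. We use this freedom to build it from a frame adapted to $k$.

We then extend the vector field to the interior, as a potential $F$ which is large near the boundary. This removes the mean curvature of the boundary from the problem. Potentials have been used in this way by Cecchini and Zeidler \cite{CZ}, and for initial data sets by Cecchini, Lesourd and Zeidler \cite{CLZ}. Our $F$ is modeled on the harmonic oscillator of \cite{WittenMorse}. The tensor $k$ enters through Witten's connection \cite{Witten}, in a twisted form as in \cite{BBCH}.

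Completing a square with the vector field $G$ leaves an inequality that is linear in $k$ and free of derivatives of $g$. It loses nothing to leading order at small scales, and this yields the barriers. Finally, the spinor current that multiplies $k_j$ converges strongly by the div-curl lemma, although the spin connections need not converge.

The approximation by vacuum data in Theorem \ref{thm:vacuum} uses the classical high frequency ansatz \cite{CB}. The closest earlier results are those of Lohkamp \cite{Lohkamp} for scalar curvature, and of Touati \cite{Touati}, who approximated small null dust data on $\R^3$ by vacuum data.

\begin{remark}
We do not know whether condition (3) of Definition \ref{def:conv} can be dropped. Our results concern initial data. They do not address the Vlasov equation in Burnett's conjecture, or uniform limits of Lorentzian metrics with no control on second fundamental forms.
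\end{remark}

This paper is organized as follows. Section \ref{sec:estimates} contains the Bochner identities, and Section \ref{sec:index} the boundary value problem. We construct barriers in Section \ref{sec:barrier} and vacuum approximations in Section \ref{sec:vacuum}. The main theorems are proved in Section \ref{sec:proofs}. A curvature computation is given in Appendix \ref{app}.

\section{Estimates of energy and momentum densities}\label{sec:estimates}

In this section, we establish two integral identities for twisted Dirac operators with a potential.

\subsection{The twisted spinor bundle and its currents}
Let $\Omega\subset\R^n$ be a closed ball with an initial data set $(g,k)$. Write $\nu$ for its outer unit normal, $\tau=\tr k$, and $k(X)$ for the vector dual to $k(X,\cdot)$. Let $\Cl_n$ be the real Clifford algebra generated by the standard basis $e_1,\dots,e_n$ of $\R^n$, with $e_a^2=-1$ and its standard inner product. Set
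\[
\Sp=P_{\rm Spin}(\Omega,g)\times_{\rm Spin}\Cl_n=\Sp^0\oplus\Sp^1,
\]
where the spin group acts by left multiplication and the splitting is by parity. This is the real form of the twisted spinor bundle of \cite{WXY} for a flat target. Tangent vectors act on $\Sp$ from the left, and vectors of $\R^n$ act from the right. The two actions commute, are skew-symmetric and are compatible with the spin connection $\nabla$. Let $D$ be the Dirac operator.

For a section $\varphi$ of $\Sp^0$ and $\xi\in\R^n$, we write $f=|\varphi|^2$ and define a vector field $I_\xi$ by
\[
\langle I_\xi,X\rangle=\langle X\varphi,\varphi\xi\rangle .
\]
We abbreviate $I_a=I_{e_a}$.

\begin{lemma}\label{lem:currents}
We have $|I_\xi|\leq|\xi|f$, and
\[
\langle\nabla_YI_\xi,X\rangle=2\langle X\nabla_Y\varphi,\varphi\xi\rangle,\qquad \dv I_\xi=2\langle D\varphi,\varphi\xi\rangle .
\]
Moreover, $\sum_aZ^a(I_a)\leq\|Z\|_1f$ for every linear map $Z\colon T_x\Omega\to\R^n$.
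\end{lemma}
\begin{proof}
The first inequality is the Cauchy--Schwarz inequality. The bilinear form $(\varphi,\psi)\mapsto\langle X\varphi,\psi\xi\rangle$ is symmetric, which gives the two derivative formulas. For the last assertion, write $Z=\sum_i\lambda_iX_i^\flat\otimes\xi_i$ with unit vectors $X_i,\xi_i$ and singular values $\lambda_i$. Then $\sum_aZ^a(I_a)=\sum_i\lambda_i\langle I_{\xi_i},X_i\rangle\leq\sum_i\lambda_if$.
\end{proof}

\subsection{Bochner identities}
Fix a unit vector $v\in\R^n$, a smooth map $F\colon\Omega\to\R^n$, and a Lipschitz vector field $G$ vanishing near $\partial\Omega$. On sections of $\Sp^0$ define
\[
\hn_X\varphi=\nabla_X\varphi+\tfrac12k(X)\varphi v,\qquad
\widehat D\varphi=D\varphi-\tfrac12\tau\varphi v,\qquad
B\varphi=\widehat D\varphi+\varphi F .
\]
Let $\mathcal A=\nabla_\nu+\nu D$, a tangential operator on $\partial\Omega$. Let $\pi=k-\tau g$, so that $J=\dv\pi$. Finally, put
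\begin{equation}\label{eq:calW}
\mathcal W(\varphi)=\big(\dv G+|F|^2-|G|^2-\tau\langle F,v\rangle\big)f-\sum_adF^a(I_a)+k(G,I_v).
\end{equation}
Since $I_v=\sum_a v_aI_a$, Lemma \ref{lem:currents} gives
\begin{equation}\label{eq:WW}
\mathcal W(\varphi)\geq Wf .
\end{equation}

\begin{proposition}\label{prop:bochner}
For every smooth section $\varphi$ of $\Sp^0$, we have
\begin{equation}\label{eq:B1}
\begin{aligned}
\int_\Omega|D\varphi+\varphi F|^2={}&\int_\Omega\Big(|\nabla\varphi|^2+\big(\tfrac14\Sc+|F|^2\big)f-\sum_adF^a(I_a)\Big)\\
&+\int_{\partial\Omega}\big(\langle\nu\varphi,\varphi F\rangle-\langle\mathcal A\varphi,\varphi\rangle\big)
\end{aligned}
\end{equation}
and
\begin{equation}\label{eq:B2}
\begin{aligned}
\int_\Omega|B\varphi|^2={}&\int_\Omega\Big(|\hn\varphi+G^\flat\otimes\varphi|^2+\tfrac12\big(\mu f-J(I_v)\big)+\mathcal W(\varphi)\Big)\\
&+\int_{\partial\Omega}\big(\langle\nu\varphi,\varphi F\rangle-\langle\mathcal A\varphi,\varphi\rangle+\tfrac12\pi(\nu,I_v)\big).
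\end{aligned}
\end{equation}
\end{proposition}
\begin{proof}
The Lichnerowicz formula gives
\begin{equation}\label{eq:lich}
\int_\Omega\big(|D\varphi|^2-|\nabla\varphi|^2\big)=\int_\Omega\tfrac14\Sc\,f-\int_{\partial\Omega}\langle\mathcal A\varphi,\varphi\rangle .
\end{equation}
By Lemma \ref{lem:currents},
\begin{equation}\label{eq:cross}
2\langle D\varphi,\varphi F\rangle=\dv\Big(\sum_aF^aI_a\Big)-\sum_adF^a(I_a).
\end{equation}
These two formulas imply \eqref{eq:B1}. The same lemma also yields
\begin{align*}
|\widehat D\varphi|^2&=|D\varphi|^2-\tfrac12\tau\dv I_v+\tfrac14\tau^2f,\\
|\hn\varphi|^2&=|\nabla\varphi|^2-\tfrac12\langle k,\nabla I_v\rangle+\tfrac14|k|^2f .
\end{align*}
We subtract, and use \eqref{eq:lich} and $\langle\pi,\nabla I_v\rangle=\dv(\pi(I_v))-J(I_v)$. This gives Witten's identity
\[
\int_\Omega\big(|\widehat D\varphi|^2-|\hn\varphi|^2\big)=\int_\Omega\tfrac12\big(\mu f-J(I_v)\big)+\int_{\partial\Omega}\big(\tfrac12\pi(\nu,I_v)-\langle\mathcal A\varphi,\varphi\rangle\big).
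\]
Furthermore, since $2\langle\hn_G\varphi,\varphi\rangle=G(f)-k(G,I_v)$, we have
\begin{align*}
|\hn\varphi|^2&=|\hn\varphi+G^\flat\otimes\varphi|^2-G(f)+k(G,I_v)-|G|^2f,\\
|B\varphi|^2&=|\widehat D\varphi|^2+2\langle D\varphi,\varphi F\rangle-\tau\langle F,v\rangle f+|F|^2f .
\end{align*}
Now \eqref{eq:B2} follows from \eqref{eq:cross} and $-\int_\Omega G(f)=\int_\Omega f\dv G$.
\end{proof}

\section{Index theory with a local boundary condition}\label{sec:index}

In this section, we produce a nonzero solution of $B\varphi=0$ for which the boundary terms in Proposition \ref{prop:bochner} are non-negative. The following is the boundary condition of \cite[Definition 3.1]{WXY}, written for even sections.

\begin{definition}
Let $N\colon\partial\Omega\to\mathbb S^{n-1}$ be smooth. A section $\varphi$ of $\Sp^0$ satisfies the \emph{boundary condition determined by $N$} if $\nu\varphi=\varphi N$ on $\partial\Omega$.
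\end{definition}

\begin{proposition}\label{prop:index}
Suppose $N$ has degree one. There is a constant $C_0$, depending only on $n$ and on upper bounds along $\partial\Omega$ for $|dN|$, $|k|$ and the second fundamental form of $\partial\Omega$, with the following property. If $F=|F|N$ and $|F|\geq C_0$ on $\partial\Omega$, then there is a nonzero smooth section $\varphi$ of $\Sp^0$ such that
\begin{gather}
\int_\Omega\Big(|\nabla\varphi|^2+\tfrac14|k|^2f\Big)\leq\int_\Omega\Big(\tfrac12\tau^2-\tfrac12\mu+\|dF\|_1\Big)f,\label{eq:apriori}\\
\int_\Omega\Big(\tfrac12(\mu-|J|)f+\mathcal W(\varphi)\Big)\leq0.\label{eq:main}
\end{gather}
\end{proposition}
\begin{proof}
On $\partial\Omega$, the map $\Theta\varphi=-\nu\varphi N$ is a symmetric involution of $\Sp^0$, and the boundary condition reads $\Theta\varphi=\varphi$. This involution anticommutes with $\nu X$ for every $X$ tangent to $\partial\Omega$, that is, with the principal symbol of $\mathcal A$. Hence the boundary condition is elliptic \cite{BB}. So $B$ is a Fredholm operator from the $H^1$-sections of $\Sp^0$ satisfying it to $L^2(\Omega,\Sp^1)$, and its kernel consists of smooth sections.

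The index does not change if we drop the zeroth order terms of $B$, deform $g$ to the Euclidean metric, and deform $N$ to the Gauss map of $\partial\Omega$. The last deformation exists because $\deg N=1$. Under the identification $\Cl_n\cong\bigwedge^*\R^n$, we arrive at the operator $d+d^*$ from even to odd forms with the absolute boundary condition. Its index is $\chi(\Omega)=1$ (cf. \cite[Theorem 5.1 and Appendix A]{WXY}). Therefore $B\varphi=0$ has a nonzero smooth solution satisfying the boundary condition.

For this solution, $2\langle\mathcal A\varphi,\varphi\rangle=\langle(\Theta\mathcal A+\mathcal A\Theta)\varphi,\varphi\rangle$. The operator $\Theta\mathcal A+\mathcal A\Theta$ has order zero and is bounded in terms of the derivatives of $\nu$ and $N$. On the other hand, $\langle\nu\varphi,\varphi F\rangle=|F|f$. So the boundary integrands in \eqref{eq:B1} and \eqref{eq:B2} are non-negative once $C_0$ is large.

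Now \eqref{eq:main} follows from \eqref{eq:B2} and $|I_v|\leq f$. To obtain \eqref{eq:apriori}, substitute $D\varphi+\varphi F=\frac12\tau\varphi v$ and $\Sc=2\mu+|k|^2-\tau^2$ in \eqref{eq:B1}, and apply Lemma \ref{lem:currents}.
\end{proof}

\section{Construction of barriers}\label{sec:barrier}

In this section, we show that a failure of the energy inequality at a single point is detected by a barrier. We first choose a frame adapted to $k$. For an orthonormal frame $\{E_a\}$ and a unit vector $v\in\R^n$, we write $E_v=\sum_av_aE_a$ and define $1$-forms
\begin{gather*}
\omega_{ab}(X)=\langle\nabla_XE_a,E_b\rangle,\qquad
\kappa_{ab}(X)=v_a\,k(X,E_b)-v_b\,k(X,E_a),\\
A_{ab}=\omega_{ab}-\kappa_{ab}.
\end{gather*}

\begin{lemma}\label{lem:frame}
Every orthonormal basis at a point $o\in M$ extends to a local orthonormal frame with $A_{ab}=0$ at $o$. For such a frame, the vector field $\alpha=\sum_{a,b}A_{ab}(E_a)E_b$ vanishes at $o$ and satisfies
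\[
\dv\alpha=\mu-J(E_v)\quad\text{at }o.
\]
\end{lemma}

The proof is a computation, which we give in Appendix \ref{app}.

\begin{proposition}\label{prop:barrier}
If $\mu-|J|<\Lambda$ at a point $o$, then $(g,k)$ admits a $\Lambda$-barrier on a small ball around $o$.
\end{proposition}
\begin{proof}
Take normal coordinates $x$ at $o$, and denote the radial vector field $\nabla(|x|^2/2)$ also by $x$. Choose $v$ and a frame as in Lemma \ref{lem:frame} such that $E_a=\partial_a$ and $J(E_v)=|J|$ at $o$. Define $c_0>0$ by $4c_0=(\Lambda-\mu+|J|)(o)$. Let $\lambda$ be a large parameter, $\rho=\lambda^{-1/3}$ and $U=\{|x|<\rho\}$. The constants $C$ and those implicit in $O(\cdot)$ below are independent of $\lambda$. We write $W(F,G)$ for the function \eqref{eq:W}.

\textbf{Step I.} Set
\[
G_0=\lambda x,\qquad F_0^a=\langle G_0,E_a\rangle,\qquad G_1=G_0-\tfrac12\alpha .
\]
Then $|F_0|=|G_0|=\lambda|x|$. The matrix of $L=dF_0-k(G_0,\cdot)\otimes v$ is
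\begin{align*}
L^a(E_i)&=\langle\nabla_{E_i}G_0,E_a\rangle+\sum_bF_0^b\,\omega_{ab}(E_i)-v_a\,k(G_0,E_i)\\
&=\langle\nabla_{E_i}G_0,E_a\rangle-\langle F_0,v\rangle\,k(E_i,E_a)+\sum_bF_0^b\,A_{ab}(E_i).
\end{align*}
The first two terms in the last line are symmetric in $i$ and $a$. Thus $L/\lambda=\mathrm{Id}+O(|x|)$, and the antisymmetric part of $L/\lambda$ is $O(|x|^2)$.

Near the identity matrix, the trace norm is smooth, is invariant under transposition, and equals the trace on symmetric matrices. It therefore differs from the trace by a term quadratic in the antisymmetric part. Hence
\[
\|L\|_1=\dv G_0-\tau\langle F_0,v\rangle+\langle G_0,\alpha\rangle+O(\lambda|x|^4).
\]
We also have $|F_0|^2-|G_1|^2=\langle G_0,\alpha\rangle-\frac14|\alpha|^2$ and $\alpha=O(|x|)$. Combining these gives
\[
W(F_0,G_1)=-\tfrac12\dv\alpha+O(|x|+\lambda|x|^4).
\]
The error is $O(\lambda^{-1/3})$ on $U$. By Lemma \ref{lem:frame}, as $\lambda\to\infty$,
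\begin{equation}\label{eq:step1}
W(F_0,G_1)+\tfrac12\Lambda=2c_0+o(1)\quad\text{uniformly on }U .
\end{equation}

\textbf{Step II.} We cut off $G_1$. Put
\[
s=\lambda|x|^2,\qquad\eta=\min\{1,\lambda^{-2}e^{s/4}\},\qquad G=(1-\eta)G_1 .
\]
Then $G$ vanishes where $s\geq8\log\lambda$, so it is supported in $\{|x|<\rho/2\}$ for large $\lambda$. Since $2\eta-\eta^2\geq\eta$, we have almost everywhere
\[
W(F_0,G)-W(F_0,G_1)\geq\eta\Big(|G_1|^2-\tfrac14|G_1(s)|-\dv G_1-C|G_1|\Big).
\]
Here $|G_1|^2=\lambda s(1+O(\lambda^{-1}))$ and $G_1(s)=2\lambda s(1+O(\lambda^{-1}))$. Moreover, $\dv G_1\leq2n\lambda$ and $C|G_1|\leq\lambda+C^2|G_1|^2/\lambda$. So for large $\lambda$ the right hand side is at least
\[
\lambda\eta\,(s/4-2n-1).
\]
This is non-negative when $s\geq8n+4$. When $s<8n+4$ we have $\eta=O(\lambda^{-2})$, so it is $O(\lambda^{-1})$. Together with \eqref{eq:step1}, this shows that for large $\lambda$
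\begin{equation}\label{eq:step2}
W(F_0,G)+\tfrac12\Lambda\geq c_0\quad\text{on }U.
\end{equation}

\textbf{Step III.} We make the potential blow up at $\partial U$. Choose a smooth radial function $\psi$ with $\psi=1$ on $\{|x|\leq\rho/2\}$, $0<\psi\leq1$ on $U$, $\psi=0$ on $\partial U$, and $|d\psi|\leq4/\rho$. Let $F=F_0/\psi$. On the shell $\{\rho/2\leq|x|<\rho\}$ we have $G=0$ and
\[
|F|^2\geq\tfrac14\lambda^{4/3}\psi^{-2},\qquad\|dF\|_1+|\tau||F|+|\Lambda|\leq C\lambda\psi^{-2}.
\]
So $W(F,G)+\frac12\Lambda\geq\frac14(1+|F|^2)$ there, if $\lambda$ is large. Fix such a $\lambda$.

On $\{|x|\leq\rho/2\}$, the function $F=F_0$ is bounded and \eqref{eq:step2} applies. This verifies (1), (3) and (4) of Definition \ref{def:barrier}. Finally, $F/|F|=F_0/|F_0|$ is smooth away from $o$ and is close to $x/|x|$, which gives (2).
\end{proof}

\section{Approximation by vacuum initial data sets}\label{sec:vacuum}

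In this section, we replace matter by high frequency gravitational waves.

\begin{proposition}\label{prop:vacuum}
Let $n\geq3$, and suppose $(g,k)$ satisfies the dominant energy condition. Then every point lies in a ball $\Omega$ carrying vacuum data $(g_j,k_j)$ such that $g_j\to g$ and $\tr_{g_j}k_j\to\tr_gk$ uniformly, and $k_j\wto k$ weakly in $L^2(\Omega)$.
\end{proposition}
\begin{proof}
We will use the conformal transformation rules
\begin{equation}\label{eq:conf}
\begin{aligned}
e^{2u}\mu(e^{2u}g,e^uk)&=\mu(g,k)-(n-1)\Delta u-\tfrac12(n-1)(n-2)|du|^2,\\
e^{u}J(e^{2u}g,e^uk)&=J(g,k)+(n-1)\,k(\nabla u,\cdot).
\end{aligned}
\end{equation}
For a vector field $X$, let $\mathcal LX$ be the trace-free part of the Lie derivative of $g$ along $X$. Consider the operator
\[
T(u,X)=\big(-(n-1)\Delta u-\langle k,\mathcal LX\rangle,\ \dv\mathcal LX+(n-1)k(\nabla u,\cdot)\big).
\]
After changing the sign of its second component, $T$ is strongly elliptic. Let $\Omega$ be a small closed ball in normal coordinates at the given point. By the G\r{a}rding and Poincar\'e inequalities, the Dirichlet problem for $T$ on $\Omega$ is coercive. Fixing $p>n$, we conclude that
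\[
T\colon W^{2,p}\cap W^{1,p}_0\to L^p
\]
is an isomorphism. The same holds on $\Omega$ for all data close to $(g,k)$ in $C^\infty$.

Assume for now that $\mu>|J|$ on $\Omega$.

\textbf{Step I.} At each point, a pair $(\mu,J)$ with $\mu>|J|$ is a positive combination of $n+1$ linearly independent vectors of the form $(|\xi|^2,|\xi|\xi)$. This persists nearby, with the same coordinate covectors $\xi$ and smooth positive coefficients. Using a partition of unity by squares, we find finitely many constant covectors $\xi_l\neq0$ and smooth functions $a_l$ with
\[
(\mu,J)=\sum_la_l^2\,\big(|\xi_l|^2,\,|\xi_l|\xi_l\big).
\]
After rescaling the $\xi_l$, we may assume that $\xi_l\neq\pm\xi_m$ for $l\neq m$.

Since $n\geq3$, there are smooth trace-free symmetric $2$-tensors $P_l$ on $\Omega$ with $P_l(\xi_l^\sharp,\cdot)=0$ and $|P_l|^2=8a_l^2$. For $\varepsilon>0$, put $\theta_l=\xi_l\cdot x/\varepsilon$ and
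\[
h=\varepsilon\sum_lP_l\cos\theta_l,\qquad g_\varepsilon=g+h,\qquad k_\varepsilon=k-\tfrac12\sum_l|\xi_l|P_l\sin\theta_l .
\]

We claim that the densities $(\mu_\varepsilon,J_\varepsilon)$ of $(g_\varepsilon,k_\varepsilon)$ are uniformly bounded and tend weakly to zero as $\varepsilon\to0$. In the computation, products of terms with different phases tend weakly to zero, while $\sin^2\theta_l\wto\frac12$. The standard expansion of scalar curvature \cite[Proposition 4]{BM} reads
\begin{align*}
\Sc(g+h)={}&\Sc(g)+\dv Z-\tfrac14|\nabla h|^2+\tfrac12\nabla_ih_{jm}\nabla^jh^{im}-\tfrac14|d\tr h|^2\\
&+O\big(|h|+|h||\nabla h|^2\big),
\end{align*}
where $Z^i=g_\varepsilon^{ir}g_\varepsilon^{jm}(\nabla_mh_{jr}-\nabla_rh_{jm})$. Since $P_l$ is trace-free and annihilates $\xi_l^\sharp$, we have $Z=O(\varepsilon)$ and $\dv Z=O(1)$. For the same reason, $\nabla_ih_{jm}\nabla^jh^{im}\wto0$ and $\tr_{g_\varepsilon}k_\varepsilon=\tr k+O(\varepsilon)$. Noting that $\frac18\sum_l|\xi_l|^2|P_l|^2=\mu$, we obtain
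\begin{equation}\label{eq:weaklimits}
\Sc(g_\varepsilon)\wto\Sc(g)-\mu,\qquad|k_\varepsilon|^2\wto|k|^2+\mu,
\end{equation}
with uniformly bounded left hand sides. Hence $\mu_\varepsilon\wto0$.

For the momentum density we use the coordinate formula
\[
J_i=\frac1{\sqrt{\det g}}\,\partial_j\big(\sqrt{\det g}\,\pi^j_i\big)-\tfrac12\pi^{jm}\partial_ig_{jm}.
\]
For $(g_\varepsilon,k_\varepsilon)$, the first term is bounded because $P_l(\xi_l^\sharp,\cdot)=0$, and it tends weakly to its value for $(g,k)$. The second term is bounded, and it tends weakly to its value for $(g,k)$ minus $\frac18\sum_l|P_l|^2|\xi_l|\xi_l$. This sum equals $J$, so $J_\varepsilon\wto0$. The claim follows.

\textbf{Step II.} We look for vacuum data of the form
\[
\big(e^{2u}g_\varepsilon,\ e^u(k_\varepsilon+\mathcal LX)\big),
\]
where $w=(u,X)$ vanishes on $\partial\Omega$ and $\mathcal L$ is still defined by $g$. By \eqref{eq:conf}, the vacuum equations become
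\begin{equation}\label{eq:system}
T_\varepsilon w+Q_\varepsilon(w)=-(\mu_\varepsilon,J_\varepsilon).
\end{equation}
Here $Q_\varepsilon$ is a quadratic form in $(w,\partial w)$ with uniformly bounded coefficients, and $T_\varepsilon$ is linear of second order. The leading coefficients of $T_\varepsilon$ converge uniformly to those of $T$. Its other coefficients are affine in $(\partial g_\varepsilon,k_\varepsilon)$, with factors depending continuously on $g_\varepsilon$. They are therefore bounded and converge weakly to those of $T$.

We observe the following. Suppose $w_\varepsilon$ is bounded in $W^{2,p}\cap W_0^{1,p}$ and $T_\varepsilon w_\varepsilon\wto0$. Then every subsequential $C^1$ limit of $w_\varepsilon$ lies in $\ker T$, so $w_\varepsilon\to0$ in $C^1$. If moreover $T_\varepsilon w_\varepsilon\to0$ in $L^p$, then $Tw_\varepsilon\to0$ in $L^p$, so $w_\varepsilon\to0$ in $W^{2,p}$.

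For small $\varepsilon$, the operator $T_\varepsilon$ differs from $T$ by a small operator plus a compact one, so it has index zero. The observation then shows that $T_\varepsilon$ is invertible with uniformly bounded inverse. It also shows that $T_\varepsilon^{-1}(\mu_\varepsilon,J_\varepsilon)\to0$ in $C^1$.

The contraction principle in $C^1$ now gives solutions $w_\varepsilon$ of \eqref{eq:system} with $w_\varepsilon\to0$ in $C^1$. They are smooth by elliptic regularity. The resulting vacuum data differ from $(g_\varepsilon,k_\varepsilon)$ by $o(1)$ uniformly, so they converge as required. By \eqref{eq:weaklimits}, the squared $L^2$-norms of their second fundamental forms tend to $\int_\Omega(|k|^2+\mu)$.

\textbf{Step III.} In general we only have $\mu\geq|J|$. Let $u=-|x|^2$, and take $\Omega$ so small that $-\Delta u>|k||du|$. By \eqref{eq:conf}, the data $(e^{2tu}g,e^{tu}k)$ satisfy the strict inequality on $\Omega$ for small $t>0$. Apply Steps I and II to them and let $t\to0$. The $L^2$ bound just obtained is uniform in $t$, and the weak topology is metrizable on bounded subsets of $L^2$. A diagonal sequence therefore has the stated properties.
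\end{proof}

\section{Proofs of Theorem \ref{thm:closed}, Theorem \ref{thm:vacuum} and Theorem \ref{thm:criterion}}\label{sec:proofs}

In this section, we prove the main theorems. The key step is the following.

\begin{proposition}\label{prop:limit}
Under the assumptions of Theorem \ref{thm:closed}, the limit $(g,k)$ admits no $\Lambda$-barrier.
\end{proposition}
\begin{proof}
Suppose $(v,F,G)$ is a $\Lambda$-barrier on $U=\{|x|<\rho\}$. Write $\tau_j=\tr_{g_j}k_j$, and let $dV_j$ be the volume element of $g_j$.

For fixed $j$, consider the constant of Proposition \ref{prop:index} for $(g_j,k_j)$ and $N=F/|F|$ on the sphere $\{|x|=r\}$. It stays bounded as $r\to\rho$, whereas $|F|\to\infty$. So the proposition applies on a ball $\Omega_j=\{|x|\leq\rho_j\}$, where $\rho_j\to\rho$ and the support of $G$ lies in the interior of $\Omega_j$.

Let $\varphi_j$ be the resulting section, $f_j=|\varphi_j|^2$, and $Y_j$ its current $I_v$. We normalize
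\begin{equation}\label{eq:norm}
\int_{\Omega_j}(1+|F|^2)f_j\,dV_j=1 .
\end{equation}
Below, $C$ denotes constants independent of $j$, and we pass to subsequences freely. The Sobolev inequalities on $(\Omega_j,g_j)$ hold uniformly in $j$, because the metrics are uniformly equivalent.

\textbf{Step I.} We first derive a uniform estimate. Let $q=2p/(p-2)$. Since $p>n$, we can choose $q'>q$ such that $H^1$ embeds compactly in $L^{q'}$. By the inequalities of H\"older, Sobolev and Kato, and interpolation,
\[
\int_{\Omega_j}\tau_j^2f_j\leq C\|\varphi_j\|_{L^q}^2\leq\int_{\Omega_j}|\nabla\varphi_j|^2+C .
\]
Insert this in \eqref{eq:apriori}, and use $\mu(g_j,k_j)\geq\Lambda$, the bound $|dF|\leq C(1+|F|^2)$ and \eqref{eq:norm}. We obtain
\begin{equation}\label{eq:bound}
\int_{\Omega_j}\big(|\nabla\varphi_j|^2+|k_j|^2f_j\big)\,dV_j\leq C .
\end{equation}
In particular, $|\varphi_j|$ is bounded in $H^1(\Omega_j)$ and in $L^{q'}(\Omega_j)$. We may assume that $|\varphi_j|$ converges in $L^{q'}_{\rm loc}(U)$.

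\textbf{Step II.} We apply \eqref{eq:main} with the vector field
\[
G_j=\frac{dV_g}{dV_j}\,G .
\]
Then $\dv_{g_j}G_j=(dV_g/dV_j)\dv_gG$. So $G_j\to G$ and $\dv_{g_j}G_j\to\dv_gG$ in $L^\infty$.

Let $W_j$ be the function \eqref{eq:W} formed from the metric $g_j$, the \emph{limit} tensor $k$, and the triple $(v,F,G_j)$. Then $|W_j-W|\leq\varepsilon_j(1+|F|^2)$, where $\varepsilon_j\to0$. Put $\sigma_j=\tr_{g_j}(k_j-k)$. The expression \eqref{eq:calW} is affine in $k$. Thus \eqref{eq:WW}, applied to $(g_j,k)$, shows that for the data $(g_j,k_j)$ we have
\[
\mathcal W(\varphi_j)\geq W_jf_j-\sigma_j\langle F,v\rangle f_j+(k_j-k)(G_j,Y_j).
\]
By \eqref{eq:main}, \eqref{eq:norm} and condition (4) of Definition \ref{def:barrier}, it follows that
\begin{equation}\label{eq:contra}
c-\varepsilon_j\leq\int_{\Omega_j}\sigma_j\langle F,v\rangle f_j\,dV_j-\int_{\Omega_j}(k_j-k)(G_j,Y_j)\,dV_j .
\end{equation}
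We shall reach a contradiction by showing that both integrals tend to zero.

\textbf{Step III.} The functions $\sigma_j$ are bounded in $L^p(U)$ and tend weakly to zero in $L^1$, hence also weakly in $L^p$. On a compact set $K\subset U$, the functions $f_j$ converge strongly in $L^{p/(p-1)}$. So the part of the first integral in \eqref{eq:contra} over $K$ tends to zero. The remaining part is at most
\[
C\,\|\sigma_j\|_{L^p}\,\big\||F|\varphi_j\big\|_{L^2}\,\|\varphi_j\|_{L^q(\Omega_j\setminus K)}\leq C\operatorname{vol}(U\setminus K)^{1/q-1/q'} .
\]
Since $K$ is arbitrary, the first integral tends to zero.

\textbf{Step IV.} For the second integral we need strong convergence of the currents. Fix a ball $U'\Subset U$ containing the support of $G$, so that $U'\subset\Omega_j$ for large $j$. Let $\chi\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For fixed $m\geq1$, let $y_j$ be the $1$-form dual to $\chi(f_j/m)Y_j$ with respect to $g_j$. By Lemma \ref{lem:currents},
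\[
|y_j|\leq2m,\qquad|\nabla y_j|\leq C\sqrt m\,|\nabla\varphi_j|,
\]
where the connections are those of $g_j$.

By \eqref{eq:bound}, both $dy_j$ and the Euclidean divergence of the vector field $X_j=\sqrt{\det g_j}\,g_j^{-1}y_j$ are bounded in $L^2(U')$. Suppose $y_j\wto y$ in $L^2(U')$. Since $g_j\to g$ uniformly, we have $X_j\wto X=\sqrt{\det g}\,g^{-1}y$. The div-curl lemma \cite{Murat} then gives $y_j(X_j)\to y(X)$ in the sense of distributions. So the local $L^2$-norms of $y_j$ converge to those of $y$, and $y_j\to y$ strongly in $L^2_{\rm loc}(U')$.

The sequence $k_j-k$ tends weakly to zero in $L^1(U')$, hence is equi-integrable. By Egorov's theorem, its pairing with a uniformly bounded sequence that converges almost everywhere tends to zero. The previous paragraph applies to every subsequence of $y_j$. We conclude that, for each $m$,
\[
\int_{U'}\chi(f_j/m)\,(k_j-k)(G_j,Y_j)\,dV_j\longrightarrow0 .
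\]

By $|Y_j|\leq f_j$, \eqref{eq:bound} and the $L^{q'}$ bound on $\varphi_j$, the rest of the second integral in \eqref{eq:contra} is at most
\[
C\Big(\int_{U'}(1+|k_j|^2)f_j\Big)^{1/2}\Big(\int_{U'\cap\{f_j>m\}}f_j\Big)^{1/2}\leq Cm^{(2-q')/4}.
\]
Letting $m\to\infty$, we see that the second integral tends to zero as well. This contradicts \eqref{eq:contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
If $\mu-|J|<\Lambda$ at some point, then $(g,k)$ admits a $\Lambda$-barrier by Proposition \ref{prop:barrier}. This contradicts Proposition \ref{prop:limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vacuum}]
A local $C^0$-weak limit of vacuum data satisfies the dominant energy condition, by Theorem \ref{thm:closed} with $\Lambda=0$. The converse is Proposition \ref{prop:vacuum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
If $\mu-|J|\geq\Lambda$, then Proposition \ref{prop:limit}, applied to the constant sequence, shows that there is no $\Lambda$-barrier. Otherwise, Proposition \ref{prop:barrier} provides one.
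\end{proof}

\appendix
\section{Frames adapted to the second fundamental form}\label{app}

In this appendix, we prove Lemma \ref{lem:frame}.

Start from an extension of the given basis that is parallel at $o$. Rotate it by the exponential of an $\mathfrak{so}(n)$-valued linear function of the coordinates. In this way the connection forms at $o$ can be prescribed arbitrarily, so we can arrange $\omega_{ab}=\kappa_{ab}$ at $o$.

All formulas below are evaluated at $o$, and repeated indices are summed. Since $A_{ab}=-A_{ba}$ vanishes at $o$, we have
\begin{equation}\label{eq:A1}
2\dv\alpha=dA_{ab}(E_b,E_a).
\end{equation}
Write $k_{ab}=k(E_a,E_b)$, $z_a=k_{ab}v_b$ and $\tau=k_{aa}$. Then
\[
\omega_{ac}(E_a)=z_c-\tau v_c,\qquad\omega_{ac}(E_b)\,\omega_{cb}(E_a)=|z|^2-|k|^2 .
\]
The structure equation therefore gives
\begin{equation}\label{eq:A2}
\begin{aligned}
\Sc&=d\omega_{ab}(E_b,E_a)+\omega_{ac}(E_a)\,\omega_{cb}(E_b)-\omega_{ac}(E_b)\,\omega_{cb}(E_a)\\
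&=d\omega_{ab}(E_b,E_a)-2|z|^2+2\tau\langle z,v\rangle-\tau^2+|k|^2 .
\end{aligned}
\end{equation}

Next, $d\kappa_{ab}(E_b,E_a)=2(\nabla_{E_b}\kappa_{ab})(E_a)$, and
\[
(\nabla_{E_b}\kappa_{ab})(E_a)=(\dv k-d\tau)(E_v)+k(E_v,\nabla_{E_b}E_b)-k(E_a,\nabla_{E_v}E_a).
\]
The last term vanishes, because $k_{ac}$ is symmetric and $\omega_{ac}$ is antisymmetric. Hence
\begin{equation}\label{eq:A3}
d\kappa_{ab}(E_b,E_a)=2J(E_v)+2|z|^2-2\tau\langle z,v\rangle .
\end{equation}
Combining \eqref{eq:A1}, \eqref{eq:A2} and \eqref{eq:A3}, we obtain
\[
2\dv\alpha=\Sc+\tau^2-|k|^2-2J(E_v)=2\mu-2J(E_v).
\]
This proves the lemma.

\begin{thebibliography}{99}

\bibitem{Bamler} R. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).

\bibitem{BB} C. B\"ar and W. Ballmann, \emph{Boundary value problems for elliptic differential operators of first order}, Surveys in Differential Geometry 17 (2012).

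\bibitem{BBCH} C. B\"ar, S. Brendle, T.-K. A. Chow and B. Hanke, \emph{Rigidity results for initial data sets satisfying the dominant energy condition}, arXiv:2304.04145.

\bibitem{BM} S. Brendle and F. C. Marques, \emph{Scalar curvature rigidity of geodesic balls in $S^n$}, J. Differential Geom. 88 (2011).

\bibitem{Burnett} G. Burnett, \emph{The high-frequency limit in general relativity}, J. Math. Phys. 30 (1989).

\bibitem{CLZ} S. Cecchini, M. Lesourd and R. Zeidler, \emph{Positive mass theorems for spin initial data sets with arbitrary ends and dominant energy shields}, Int. Math. Res. Not. (2024).

\bibitem{CZ} S. Cecchini and R. Zeidler, \emph{Scalar and mean curvature comparison via the Dirac operator}, Geom. Topol. 28 (2024).

\bibitem{CB} Y. Choquet-Bruhat, \emph{Construction de solutions radiatives approch\'ees des \'equations d'Einstein}, Comm. Math. Phys. 12 (1969).

\bibitem{GW} S. Green and R. Wald, \emph{New framework for analyzing the effects of small scale inhomogeneities in cosmology}, Phys. Rev. D 83 (2011).

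\bibitem{Gromov} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).

\bibitem{HL} C. Huneau and J. Luk, \emph{Burnett's conjecture in generalized wave coordinates}, arXiv:2403.03470.

\bibitem{Lohkamp} J. Lohkamp, \emph{Scalar curvature and hammocks}, Math. Ann. 313 (1999).

\bibitem{Lott} J. Lott, \emph{Index theory for scalar curvature on manifolds with boundary}, Proc. Amer. Math. Soc. 149 (2021).

\bibitem{LR} J. Luk and I. Rodnianski, \emph{High-frequency limits and null dust shell solutions to the Einstein equations}, arXiv:2009.08968.

\bibitem{Murat} F. Murat, \emph{Compacit\'e par compensation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 5 (1978).

\bibitem{Touati} A. Touati, \emph{High-frequency solutions to the constraint equations}, Comm. Math. Phys. 402 (2023).

\bibitem{Tsang} T.-Y. Tsang, \emph{Dihedral rigidity for cubic initial data sets}, arXiv:2108.08942.

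\bibitem{WXY} J. Wang, Z. Xie and G. Yu, \emph{On Gromov's dihedral extremality and rigidity conjectures}, arXiv:2112.01510.

\bibitem{Witten} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981).

\bibitem{WittenMorse} E. Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. 17 (1982).

\end{thebibliography}
\end{document}
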